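# Convergence of Lipschitz level lines to SLE(4)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dobrushin interface of the uniform integer-valued Lipschitz function on the triangular lattice converges to chordal SLE(4), which answers a question of Schramm. The same holds for the loop O(2) model with any edge weight $x\in[1/\sqrt2,1]$. As a consequence, the limiting Gaussian free field has variance constant $2/\pi$ for all these $x$.

## 1. Introduction and main theorems

In [Sch07, Problem 2.2], Schramm considered a uniformly chosen integer-valued Lipschitz function on the triangular lattice, with two consecutive values prescribed on two boundary arcs. He asked whether the function converges to the Gaussian free field, and whether the level line separating the arcs converges to SLE(4). The level lines form the loop O(2) model with edge weight $x=1$, and $\kappa=4$ is predicted for all $x\ge1/\sqrt2$, see [Nie82, KN04].

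Macroscopic loops were found for $x=1/\sqrt2$ in [DGPS21], for $x=1$ in [GM21], and on the whole interval in [GL25]. The recent preprints [OA26a, OA26b] prove convergence to a multiple of the free field in smooth domains. They settle the field part of Schramm's problem, but leave open the convergence of curves and give no closed value for the multiple. Convergence to SLE(4) is known for some other models, including the harmonic explorer [SS05], the discrete free field [SS09] and real-valued Lipschitz functions [OA26c].

Here we settle the curve part. We use the scheme applied to the Ising model in [CDHKS14]: a bound on unforced crossings gives tightness, and one martingale observable identifies the driving process. Both inputs have to be proved in slit domains with arbitrarily rough boundaries. The values along the slit are not extremal for the height, so monotonicity does not reduce the crossing bound to regular shapes. We obtain it by showing, scale by scale, that a level line cannot follow the boundary. The observable is the mean height, for which no exact discrete harmonicity is known. We prove its asymptotic harmonicity by a local argument that does not see the boundary.

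*Definition of the model.* Let $\mathbb T$ be the triangular lattice with unit edges, and fix $x\in[1/\sqrt2,1]$. Take a finite $V\subset\delta\mathbb T$ and integer boundary values $\xi$. Consider the integer extensions $h$ of $\xi$ that change by at most $1$ along every edge meeting $V$. The measure $\mathbb P^\xi_V$ weights $h$ by a factor $x$ for each such edge along which it changes.

We say that $V$ *has no holes* if $V^c$ is connected. In this case, under $\mathbb P^0_V$, the level lines are disjoint loops on the hexagonal lattice with weight $2^{\#\text{loops}}x^{\#\text{edges}}$. Given the loops, the jumps across them are independent fair signs. We regard $h$ as constant on hexagons and write $(h,f)=\int hf$.

*Dobrushin boundary conditions.* A *discrete domain* is a bounded simply connected domain $\Omega$ whose boundary consists of lattice edges. Its set of interior sites is $V(\Omega)$. In a *Dobrushin domain* $(\Omega;a,b)$, the midpoints $a,b$ of two boundary edges are marked, and the boundary values are $0$ on the counterclockwise arc $(ab)$ and $1$ on $(ba)$. No site may receive both values.

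The *interface* $\gamma$ is the level line from $a$ to $b$. It has height $1$ on its left and $0$ on its right. Given an initial segment, its continuation is the interface of the Dobrushin domain obtained by deleting the visited triangles. Let $\psi$ be the indicator of the left side of $\gamma$, and $V^\circ$ the set of interior sites not adjacent to $\gamma$. Then $V^\circ$ has no holes, and
$$\text{given }\gamma,\text{ the function }h-\psi\text{ has law }\mathbb P^0_{V^\circ}.\tag{1}$$

*Statement of the theorems.* Curves are compared in the uniform distance modulo increasing reparametrization.

**Theorem 1 (Convergence of the interface).** *Let $\Omega$ be a Jordan domain with distinct boundary points $a,b$. Let $(\Omega^\delta;a^\delta,b^\delta)$ be Dobrushin domains of mesh $\delta$, bounded by Jordan curves converging to $\partial\Omega$, with $a^\delta\to a$ and $b^\delta\to b$. For every $x\in[1/\sqrt2,1]$, the interface converges in law to chordal $\mathrm{SLE}(4)$ from $a$ to $b$ in $\Omega$.*

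We use the following result, for discs only. Let $G_D$ be the kernel of $(-\Delta)^{-1}$ with Dirichlet conditions in $D$.

**Theorem 2 ([OA26a]).** *There is $\sigma=\sigma(x)\in(0,\infty)$ with the following property. Approximate a $C^2$ Jordan domain $D$ from inside by lattice domains with uniformly converging boundaries, and impose zero boundary values. Then the variables $(h,f)$, $f\in C_c^\infty(D)$, converge jointly to a centred Gaussian field with covariance $\sigma^2G_D$.*

**Theorem 3 (Value of the constant).** *For all $x\in[1/\sqrt2,1]$, one has $\sigma(x)^2=2/\pi$.*

*Remark 1.* Theorem 2 is taken from a preprint and is used only in Section 4. The crossing bound and tightness do not depend on it. We do not treat the convergence of the whole loop ensemble.

## 2. Monotonicity and circuit estimates

In Sections 2 and 3 the mesh is $1$. Constants $c,C,\alpha>0$ may depend on $x$. We write $B(z,r)$ for discs, $A(z,r,R)$ for annuli, and $\Lambda_n$ for graph balls.

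*Cells and systems.* Call the upward faces of $\mathbb T$ *cells*. Every edge belongs to exactly one cell, so the weight of $h$ is $\prod_Tq(h|_T)$. Here $q=1$ if $h$ is constant on $T$, $q=x^2$ if it takes exactly two consecutive values, and $q=0$ otherwise.

The same weight defines a measure on any *system*. By this we mean a finite set of sites with a family of triples, in which some sites are constrained to a set $\{k\}$ or $\{k,k+1\}$, at least one in each component. The *free* measure $\mathbb P^{\rm f}_V$ uses the cells contained in $V$ and constrains the sites adjacent to $V^c$ to $\{0,1\}$. It is invariant under $h\mapsto1-h$.

*Cuts and spins.* We recall the representation of [GM21, GL25]. A cell with $h|_T\subset\{2j,2j+1\}$ is declared *cut* with probability $x^2/q(h|_T)$, independently of the others. The cut has *level* $2j+\frac12$, and it is *even* or *odd* according to $j$. A *contour* is a cycle of the hexagonal lattice all of whose cells are cut. These cells have a common level. A cut cell has constant weight $x^2$, so a contour makes its two sides independent, and the law inside is a shifted free measure.

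Encode $h=0,1,2,3$ modulo $4$ by the spins $(\mathsf b,\mathsf w)=(+,+),(+,-),(-,-),(-,+)$. The spins determine the increments of $h$. The *black data* consist of $\mathsf b$ and the cuts. Given the black data, $\mathsf w$ takes independent fair values on the clusters of uncut cells, except where it is prescribed.

A measure is *admissible* if it is $\mathbb P^0_V$, for some $V$ without holes, conditioned on the status of some *examined* cells and on $\mathsf b$ at their vertices. A region is *clear* if its sites lie in $V$ and all examined cells meeting it are even cuts.

Part (iii) of the next lemma is due to [GL25], see also [OA26a], and (ii) is an absolute-value inequality of the type studied in [LO24]. We include proofs of the versions we need.

**Lemma 4.**

(i) *In any system, $h$ is positively associated and increases with the constraints. Replacing a boundary cell whose exterior values are all $\le0$ by the constraint $\{0,1\}$ on its other vertices raises the law. In particular, $\mathbb P^\xi_V\preceq\mathbb P^{\rm f}_V$ if $\xi\le0$.*

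(ii) *If all constraints are $\{0,1\}$ or $\{1\}$, then $|h-\frac12|$ and the set of cells not cut at level $\frac12$ are jointly positively associated.*

(iii) *Under an admissible measure, the triple $(\mathsf b,\text{even cuts},-\text{odd cuts})$ is positively associated.*

*Proof.* (i) The weights are log-supermodular, so the FKG and Holley inequalities apply. For the replacement, note that the other vertices of the cell have heights at most $1$, and that lowering some of them from $1$ to $0$ does not decrease $q$. This is Holley's condition.

For (ii) and (iii), given $y_T\in[0,1]$, put
$$Z(y)=\sum_s\prod_T\big(y_T+(1-y_T)\mathbf 1[s\text{ is constant on }T]\big),$$
where $s$ runs over signs, some of which may be fixed to $+$. This function is increasing, and it is log-supermodular by Griffiths' second inequality. Expanding the product gives a random-cluster measure. Under it, the set of cells contributing $y_T$ is positively associated and stochastically increasing in $y$.

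(ii) With $\varphi=h-\frac12$, the weight of $|\varphi|$ is $Z(y)\prod_Tq(|\varphi|\,|_T)$, where $y_T=x^2\mathbf 1[|\varphi|\equiv\frac12\text{ on }T]$. This weight is log-supermodular. Given $|\varphi|$, the cuts of level $\frac12$ have the random-cluster law with parameter $y$, which decreases with $|\varphi|$. The claim follows.

(iii) Let $y_T$ be $x^2$, $1$ or $0$ for unexamined, examined cut and examined uncut cells respectively. Put $y_T^\pm=y_T\mathbf 1[\mathsf b\equiv\pm\text{ on }T]$. Each domain wall of $\mathsf w$ lies in a region of constant $\mathsf b$. Hence the weight of $\mathsf b$ is proportional to
$$x^{\#\{uv:\ \mathsf b_u\ne\mathsf b_v\}}Z(y^+)Z(y^-),$$
and each factor is log-supermodular. Given $\mathsf b$, the even and odd cuts are independent, with parameters $y^+$ and $y^-$. These are increasing and decreasing in $\mathsf b$ respectively. ∎

**Theorem 5 ([GM21], [GL25, Appendix A]; see also [OA26a, Section 2]).** *For $n\ge3$, with $\mathbb P^{\rm f}_{\Lambda_{2n}}$-probability at least $c$, an odd contour surrounds $\Lambda_n$.*

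**Lemma 6.** *Let $n\ge3$.*

(i) *For every $K$ there are $M,c_K>0$ as follows. Suppose that a system has constraints $\ge-K$ and contains $\Lambda_{Mn}$ as an unconstrained piece of the lattice. With probability at least $c_K$, a circuit in $\Lambda_{Mn}$ with $h\ge K$ surrounds $\Lambda_n$.*

(ii) *If $\Lambda_{3n}$ is clear for an admissible measure, then with probability at least $c$ an even contour in $\Lambda_{2n}$ surrounds $\Lambda_n$.*

*Proof.* (i) If the constraints are $\ge k$, lower them all to $\{k-1,k\}$. Consider the event that a circuit in $\Lambda_{2m}$ with $|h-k+\frac12|\ge\frac32$ surrounds $\Lambda_m$. By Lemma 4(ii), shifted, it becomes less likely when we cut around $\Lambda_{2m}$. Theorem 5 and symmetry thus give a circuit with $h\ge k+1$ with probability at least $c/2$. Condition on the outermost one, halve $m$, and repeat.

(ii) Drop the conditions on cells meeting $\Lambda_{3n}$ and impose odd cuts around $\Lambda_{2n}$. Both operations lower the probability, by Lemma 4(iii). Now apply Theorem 5 to $h+2$. ∎

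Cover a closed curve by small balls and use positive association. This gives circuits as in (i), or contours as in (ii), in any large topological annulus, with probability bounded below in terms of its shape. Examining concentric annuli one after another, we also get, for a clear annulus with $r\ge1$,
$$\mathbb P[\text{no even contour in }A(z,r,R)\text{ surrounds }z]\le C(r/R)^\alpha.\tag{2}$$

*Mixing.* An event on one side of an annulus $A$ is *screened* if it has one of two forms. Either it depends only on black data, or it is the intersection of two events: an arbitrary one, and the event that an even contour in a specified further annulus separates the support of the first from $A$.

**Lemma 7.** *Let $A$ be a large topological annulus that is clear for an admissible $\mathbb P$. For screened events $E,E'$ on opposite sides of $A$,*
$$C^{-1}\mathbb P[E]\mathbb P[E']\le\mathbb P[E\cap E']\le C\,\mathbb P[E]\mathbb P[E'],$$
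*where $C$ depends on the shape of $A$. For $A=A(z,r,R)$ with $R/r$ large, one can take $C=1+O((r/R)^\alpha)$.*

*Proof.* Given the black data, $E$ and $E'$ are independent, and the conditional probability of each depends only on its own side. So we may assume that each prescribes black data.

Split $A$ into five concentric annuli. Let $D_-,D,D_+$ be the events that fixed cycles in the first, third and fifth are even contours. Let $p$ be a lower bound, valid whenever $A$ is clear, for the probability that the second and fourth contain separating even contours. For any black data $\zeta$ off $A$,
$$p\,\mathbb P[D\mid D_-,D_+]\le\mathbb P[D\mid\zeta]\le\mathbb P[D\mid D_-,D_+].$$
The upper bound follows by conditioning further on $D_\pm$. For the lower bound, condition on the two contours farthest from the middle. After this, conditioning on $D_\pm$ has no effect, and forgetting the two contours lowers the probability.

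Since $E$ and $E'$ are independent given $D$,
$$\frac{\mathbb P[E\cap E']}{\mathbb P[E]\mathbb P[E']}=\frac{\mathbb P[D\mid E]\,\mathbb P[D\mid E']}{\mathbb P[D]\,\mathbb P[D\mid E\cap E']}\in[p^2,p^{-2}].$$
The last assertion follows from (2). ∎

Using half of a clear annulus for screening, we obtain:

**(M)** *Conditioning on black data on one side of $A(z,r,R)$ changes the law of the spins and cuts on the other side by at most $C(r/R)^\alpha$ in total variation.*

Two measures $\mathbb P^0_V$ conditioned on the same even contour agree inside it. By (M), they therefore converge, as $V$ exhausts $\mathbb T$, to a measure $\mu$ on spins and cuts. Its spin marginal is invariant under all lattice symmetries. The statements above pass to the limit, so we count $\mu$, conditioned on finitely many cells, as admissible.

Let $\mu_V$ be $\mu$ conditioned on even cuts at all cells of a large disc that are not contained in $V$. Each component of $V^c$ then has a level. Conditionally on all these levels being equal, and normalized to $\frac12$, the law in $V$ is $\mathbb P^{\rm f}_V$. If $V$ has no holes, no further conditioning is needed.

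**Lemma 8.**

(i) *Suppose that $r\ge1$, $\xi\le0$, and every component of $V^c$ has diameter at least $r$ and meets $B(z,Kr)$. Under $\mathbb P^\xi_V$, the probability that a path of diameter at least $r$ with $h\ge2j$ meets $B(z,Kr)$ is at most $(1-c_K)^j$.*

(ii) *Let $V$ have no holes, and let $N(u,v)$ be the number of loops surrounding both $u$ and $v$. If $\operatorname{dist}(u,V^c)\le R$, then under $\mathbb P^0_V$*
$$\|N(u,v)\|_{L^2}\le C\log\Big(2+\frac R{1+|u-v|}\Big).$$

*Proof.* (i) With $\mu_V$-probability at least $c_K$, a connected set of even cuts intersects every path of diameter at least $r/2$ that meets $B(z,Kr)$. For large $r$ use contours in overlapping annuli, and for bounded $r$ cut all the cells concerned. On this event all levels of $V^c$ agree.

Let $\mathcal D$ be the set of sites joined to $V^c$ by paths with $h\le1$. We have shown that $\mathcal D$ meets all the paths above with $\mathbb P^{\rm f}_V$-probability at least $c_K$. This event is decreasing, so the same holds under $\mathbb P^\xi_V$. The sites adjacent to $\mathcal D$ have height $2$. Given $\mathcal D$, the remaining set has boundary values $2$ and satisfies the same geometric assumption. Iterate $j$ times.

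(ii) Group the loops by their distance to $u$ into the ranges $[0,r_0]$ and $(r/2,r]$, where $r_0=1+|u-v|$ and $r=2r_0,4r_0,\dots$. Loops in the group of scale $r$ have diameter at least $cr$. Condition on the outermost one. If there are $n$ further loops in the group, then with probability at least $c$ their random signs raise the height by $\sqrt n$. By (i), applied inside the outermost loop, the size of the group has tail at most $Ce^{-c\sqrt n}$. Summing over the groups gives the claim. ∎

The independence of the signs gives, under $\mathbb P^0_V$,
$$\mathbb E[h(u)h(v)]=\mathbb EN(u,v),\qquad \mathbb E(h,f)^4\le3\,\mathbb E\Big(\iint f(u)f(v)N(u,v)\Big)^2.\tag{3}$$
Hence averages of $h$, with bounded weights, over a disc of radius $r$ within distance $Kr$ of $V^c$ have fourth moments at most $C_K$.

## 3. Tightness and crossing bounds

Consider quadrilaterals $Q\subset\Omega$ with two opposite *marked* sides, whose other two sides lie on $\partial\Omega$. A *crossing* of $Q$ joins the marked sides, and $\ell(Q)$ is the extremal length of the family of crossings.

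**Condition C.** *There are $\ell_0,\eta>0$ such that, in every Dobrushin domain, $\mathbb P[\gamma\text{ crosses }Q]\le1-\eta$ whenever $\ell(Q)\ge\ell_0$ and both unmarked sides lie on the same one of the arcs $(ab)$, $(ba)$.*

By the domain Markov property, this bound at time zero in all domains suffices for the next theorem. See [CDHKS14, Section 2] and [KS17, Sections 2 and 4].

**Theorem 9 ([KS17]).** *Assume Condition C. Then the crossing probability is at most $Ce^{-c\ell(Q)}$. The conformal images of the interfaces in $(\mathbb D;-1,1)$ are tight as curves. Every subsequential limit is described by a Loewner evolution with a continuous driving function, and the driving functions converge locally uniformly, jointly with the curves.*

**Theorem 10.** *Condition C holds for every $x\in[1/\sqrt2,1]$.*

We first treat the free measure. Call a site *positive* if $h\ge1$ and *negative* otherwise. Paths are regarded as curves along lattice edges. Let $\Omega$ be a discrete domain and $d(z)=\operatorname{dist}(z,\partial\Omega)$. Let $\Phi$ map the strip $\mathbb R\times(0,\pi)$ conformally onto $\Omega$, and put $S_L=\Phi([-L,L]\times(0,\pi))$.

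**Proposition 11.** *For every $\varepsilon>0$ there is $L$ with the following property. If $V\subset V(\Omega)$ has no holes and contains all sites of $S_L$, then*
$$\mathbb P^{\rm f}_V[\text{a positive path in }V\text{ crosses }S_L]\le\varepsilon.$$

Let $\mathcal C$ be the union of $V^c$ and all paths that start in $V^c$ and then visit only negative sites of $V$. Off $\mathcal C$, the height is conditionally symmetric about $1$, whereas the free measure is symmetric about $\frac12$. The next lemma exploits this difference.

**Lemma 12.** *There is $M$ with the following property. Let $V\subset V(\Omega)$ have no holes. Let $z_1,\dots,z_n\in\Omega$ be such that $d(z_j)\ge M$ and the discs $B(z_j,Md(z_j))$ are disjoint. Then*
$$\mathbb P^{\rm f}_V\big[\mathcal C\text{ misses all the discs }B_j=B(z_j,d(z_j)/100)\big]\le Ce^{-cn}.$$

*Proof.* We may assume that the sites of all $B_j$ lie in $V$. Let $m_j$ be the average of $h-\frac12$ over $B_j$, and put $\Sigma=\sum_j\tanh m_j$.

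Condition on a value of $\mathcal C$ that misses the discs. The sites adjacent to $\mathcal C$ have height $1$, and the remaining set has no holes and boundary values $1$. Thus $m_j-\frac12$ is symmetric, and its variance is bounded by (3). It follows that $\mathbb E[\tanh m_j\mid\mathcal C]\ge2\beta$ for some $\beta>0$ independent of $M$. Since $\Sigma\le n$, we get $\mathbb P[\Sigma\ge\beta n\mid\mathcal C]\ge\beta$.

It remains to show that $\mathbb P^{\rm f}_V[\Sigma\ge\beta n]\le Ce^{-cn}$. Work under $\mu_V$. Call $j$ *good* if an even contour in $A(z_j,2d(z_j),Md(z_j)/2)$ surrounds $z_j$. By (2), the bad indices are dominated by independent trials with parameter $CM^{-\alpha}$. Choose $M$ so that this is below $\beta/4$. Then at most $\beta n/2$ indices are bad, except with exponentially small probability.

A contour that makes $j$ good surrounds a site of the unbounded connected set $V^c$. It therefore meets $V^c$ and has level $\frac12$. Flipping $\mathsf w$ inside the outermost such contour reverses $m_j$ and preserves the other averages. So, given the black data, the good terms of $\Sigma$ have independent fair signs. Hoeffding's inequality finishes the proof. ∎

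Suppose now that $V$ contains all sites of $S_4$, and put $R=d(\Phi(i\pi/2))$. For an interval $I\subset[0,1]$, let $H(I,t)$ be the event that a positive path crosses $\Phi(I\times(0,t])$ from left to right.

**Lemma 13.** *For all sufficiently small $t_0>0$ and all $R\ge t_0^{-4}$, one has $\mathbb P^{\rm f}_V[H([0,1],t_0)]\le\frac12$.*

*Proof.* **Step 1: the cost of avoiding a curve.** There is $c_0>0$ such that, for $z\in S_2$, the increasing event $\{\mathcal C\cap B(z,c_0d(z))=\emptyset\}$ has probability at least $c$. For large $d(z)$, Lemma 6(i) gives a positive circuit around this disc inside $B(z,d(z)/10)$. For bounded $d(z)$, require all sites of $V$ within distance $d(z)+1$ to be positive; each is so with probability $\frac12$.

Call these discs *small*. By positive association, $\mathcal C$ misses any $k$ given small discs with probability at least $c^k$.

**Step 2: a recursion.** Let $R^{-1/4}\le t\le t_0$, $|I|\ge\sqrt t$ and $t^{48}\le s<t$. Let $I_1,I_3$ be the first and last thirds of $I$. We claim that
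$$\mathbb P[H(I,t)]\le\mathbb P[H(I_1,s)]+\mathbb P[H(I_3,s)]+t^{-C}e^{-ct^{-1/3}}.\tag{4}$$

Suppose that $H(I,t)$ occurs and the two events on the right do not. Then the path meets $\Phi(I_i\times[s,t])$ for $i=1,3$. Cover each of these sets by $O(1/s)$ small discs, and fix one disc from each cover. Let $H'$ be the increasing event that a positive path in $\Phi(I\times(0,t])$ joins the two discs.

Join their centres by the curve which, in strip coordinates, goes vertically to height $\pi/2$, then horizontally, then vertically down. It is covered by $O(\log(1/s))$ small discs. With probability at least $t^C\mathbb P[H']$, the event $H'$ occurs and $\mathcal C$ misses all these discs and the two chosen ones.

On this event we obtain a closed curve in $S_2$ that avoids $\mathcal C$. It does not wind around any site of $V^c$, and hence not around any point of $\mathcal C$. It does wind around $B(z,d(z)/100)$ for every $z=\Phi(u+2it)$ with $u$ in the middle ninth of $I$.

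Take such values of $u$ with spacing $t$. By Koebe's theorem, this gives at least $ct^{-1/2}$ disjoint discs, and $ct^2R\le d(z)\le Ct^{-2}R$. In particular $d(z)\ge c\sqrt R\ge M$. One of the $O(\log(1/t))$ dyadic ranges of radii contains at least $ct^{-1/3}$ of the discs. These are disjoint and of comparable size, so we can select a fixed fraction of them satisfying the assumption of Lemma 12. Hence $t^C\mathbb P[H']\le Ce^{-ct^{-1/3}}$. Summing over the pairs of discs proves (4).

**Step 3: the lattice scale.** If $|I|\ge R^{-1/8}/3$, then $H(I,R^{-6})$ is empty. Indeed, Brownian motion from $\Phi(i\pi/2)$ would hit such a path before $\partial\Omega$ with probability at least $c|I|$. Every edge of the path has bounded hyperbolic length, so it is hit with probability $O(R^{-6})$. Only $O(R^4)$ edges lie within distance $R^2$ of the starting point. By Beurling's estimate, this distance is reached with probability $O(R^{-1/2})$. For large $R$ these bounds are contradictory.

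**Step 4: iteration.** Start from $([0,1],t_0)$ and apply (4) with $s=t^2$ while $t>R^{-1/8}$. Then apply it once with $s=R^{-6}$ and use Step 3. At stage $k$ we have $|I|=3^{-k}$ and $t=t_k=t_0^{2^k}$, so the assumptions hold throughout. The resulting bound is $\sum_k2^kt_k^{-C}\exp(-ct_k^{-1/3})$, which is below $\frac12$ for small $t_0$. ∎

We need a geometric fact, used also in [KS17]. Suppose that some path in $V(\Omega)$ crosses $Q$. Choose a crosscut $\chi$ of $Q$ between the unmarked sides whose length $r$ is at most twice the infimum. Then $r\ge1$, and for large $\ell(Q)$
$$\text{every crossing of }Q\text{ has diameter at least }cr\sqrt{\ell(Q)}.\tag{5}$$
To see this, restrict the Euclidean metric to the $r$-neighbourhood of a crossing of diameter $D$. Every such crosscut has length at least $r/2$ in this metric, so $1/\ell(Q)\ge r^2/(4\pi(D+r)^2)$.

A *sign cluster* is a cluster of sites with respect to the cells not cut at level $\frac12$. The sign of $h-\frac12$ is constant on it. Under a free measure, given the sign clusters of some sites, the remaining sites again carry the free measure.

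*Proof of Proposition 11.* We first show that $S_4$ has no positive crossing with probability at least $c$.

Let $R\ge t_0^{-4}$. Require that $H([0,1],t_0)$ and its analogue at the upper side both fail. Also cover $\Phi([0,1]\times[t_0,\pi-t_0])$ by boundedly many small discs, and require negative circuits around them as in Step 1. These events are decreasing, and together they exclude a positive crossing.

If $R<t_0^{-4}$, Beurling's estimate shows that a curve in $S_1$ of bounded diameter joins the two unmarked sides. It suffices to make the nearby sites negative.

Now take $n$ translates of $S_4$ along the strip, separated by rectangles of length $\ell$. Draw the vertical crosscut in the middle of each rectangle, and reveal the sign clusters of the endpoints of all edges meeting it. If one of them reaches a translate of $S_4$, then by (5) it crosses a fixed annulus $A(z_0,2r,cr\sqrt\ell)$ with $z_0\in\partial\Omega$. An even contour in this annulus has level $\frac12$ and prevents this. So, by (2), no translate is reached, with probability tending to $1$ as $\ell\to\infty$.

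In that case the unrevealed set has no holes, and different translates meet different components of it. All $n$ are then crossed with conditional probability at most $(1-c)^n$. Choose $n$ and then $\ell$ large. ∎

*Proof of Theorem 10.* By symmetry, assume that the unmarked sides lie on $(ab)$. Put $V=V(\Omega)$. Fix a large $L$ for which Proposition 11 holds with $\varepsilon=\frac12$. If $\ell(Q)$ is large, Teichmüller's annulus theorem gives strip coordinates in which $(ba)$ and one marked side lie in $\{\operatorname{Re}<-4L\}$, and the other marked side lies in $\{\operatorname{Re}>4L\}$. If $\gamma$ crosses $Q$, the sites on its left contain a positive crossing of $S_L$.

Call a cell meeting both $V$ and $V^c$ *wired* if its exterior values are all $1$. Its interior vertices see $(ba)$ with harmonic measure at least $c$, so they lie in $\{\operatorname{Re}<-3L\}$. Replace all other boundary cells by free constraints; for a cell with exterior values $0$ and $1$ this changes nothing. By Lemma 4(i), the resulting measure $\mathbb P'$ dominates the original one.

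Let $\mathcal K$ be the union of the sign clusters of the exterior vertices of wired cells. Put $Q'=\Phi([-3L,-2L]\times(0,\pi))$. Given $\mathcal K$, the set $V\setminus\mathcal K$ has no holes and carries the free measure. By Proposition 11, it is enough to prove that
$$\mathbb P'[\mathcal K\text{ does not cross }Q']\ge c.\tag{6}$$

Take $\chi,r$ for $Q'$ as in (5), and let $z_0$ be an endpoint of $\chi$. Put $A=A(z_0,2r,Kr)$, where $K$ is a large constant independent of $L$. Let $\Omega'$ be the component of $\Omega\cap B(z_0,Kr)$ containing $\chi$. For large $L$, by (5), it misses one marked side of $Q'$.

If it misses the left side, put $U=A\cap\Omega'$. Otherwise, let $U$ be the intersection of $A$ with the part of $\Omega$ to the right of $\chi$. In both cases $U$ is a union of components of $A\cap\Omega$ containing no interior vertex of a wired cell, and every crossing of $Q'$ crosses $A$ within $U$.

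Other parts of $\Omega$ may enter $A$, so we complete $U$ on a separate sheet. Take a new copy of the lattice in $A$, and identify its sites in $U$ with those of $V$. Its cells replace the old cells contained in $A$ that have a vertex in $U$, together with the constraints these produced. Constrain the new sites at the rim of $A$ to $\{0,1\}$.

All constraints of this system are $\{0,1\}$ or $\{1\}$. By Lemma 6(i), applied to $1-h$, with probability at least $c$ a negative circuit goes around the new annulus. Then $\mathcal K$ does not cross $A$ within $U$. By Lemma 4(ii), the last event becomes more likely when we condition the replaced boundary cells to be cut at level $\frac12$. This conditioning restores $\mathbb P'$ on $V$, and (6) follows. ∎

## 4. The martingale observable and identification of the limit

We return to mesh $\delta$. Sets in the plane are fixed before $\delta\to0$.

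**Theorem 14.** *Let Dobrushin domains contained in a fixed disc converge to $(\Omega;a,b)$, $a\ne b$, in the Carathéodory sense. Let $\omega$ be the harmonic measure of $(ba)$. For $f\in C_c^\infty(\Omega)$,*
$$\mathbb E(h,f)\to(\omega,f),\qquad\operatorname{Var}(h,f)\to\sigma^2G_\Omega(f,f).$$

This will follow from a local statement. Let $e_1,e_2,e_3$ be unit normals to the lattice directions with $e_1+e_2+e_3=0$, and put $u_i(z)=z\cdot e_i$. The disc $O=B(e_1/4,1/10)$ lies in $\{u_1<\frac12,\ u_2<0,\ u_3<0\}$.

Fix $f\in C_c^\infty(O)$. The variable $X=(h,\Delta f)$ depends only on the spins in $O$. Fix a bounded continuous $g$ with mean zero under $\mathcal N(0,\sigma^2\|\nabla f\|_2^2)$.

**Proposition 15.** *Let $\nu$ be Dobrushin measures in domains that contain $B(0,6)$ and lie in a fixed disc. Then $\nu[g(X)F]\to0$, uniformly over functions $|F|\le1$ of the heights outside $B(0,3)$.*

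The proof is unchanged if the picture is translated or dilated. We start with product observables under $\mu$. The idea of moving separated observables by reflection positivity and analytic continuation is taken from [OA26a, OA26b]; see [DKLM26, ADHLM26] for related arguments in the six-vertex model.

**Lemma 16.** *Let $K_1,\dots,K_4\subset B(0,2)$ be compact sets, one in each open sector cut out by the lines $u_2=0$ and $u_3=0$, with $K_1\subset\{u_1>\frac12,\ u_2<0,\ u_3<0\}$. Then $\mu[g(X)F_1F_2F_3F_4]\to0$ for any functions $|F_i|\le1$ of the spins within distance $o(1)$ of $K_i$.*

*Proof.* Call an arrangement of compact sets *null* if this conclusion holds for it.

In a domain symmetric about a lattice line, the two halves are conditionally independent and identically distributed given the line. Hence $\mu$ is reflection positive in lattice lines.

Suppose that all the sets lie in $\{u_1>\frac12\}$. Let $\theta$ be the reflection in a lattice line within $O(\delta)$ of $u_1=\frac12$. Then
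$$\big|\mu[g(X)F_1F_2F_3F_4]\big|^2\le\mu[g(X)g(\theta X)].$$
Apply Theorem 2 in large discs and use (M); by (3), the $O(\delta)$ displacement is negligible. Since $f$ and its reflection have disjoint supports, $X$ and $\theta X$ converge to independent Gaussians. So the right side tends to zero, and the arrangement is null.

Next suppose that a line in a lattice direction avoids $\overline O$ and all the sets. Translate the sets on the side not containing $O$ away from the line, along its normal, by $s$. We claim that the original arrangement is null if the new one is null for all large $s$.

Let $\tau$ be the normal translation by two rows. By reflection positivity in consecutive rows, $\tau$ is a positive self-adjoint contraction for the form $\mu[\theta F\cdot F']$. Let $F,F'$ be bounded functions on opposite sides of the line, at distance at least $2\varepsilon$ from it. With $n_0=\lfloor\varepsilon/(\sqrt3\delta)\rfloor$, the spectral theorem gives
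$$\mu[F\,\tau^nF']=\int_{(0,1]}\lambda^{n_0+n}\,dm(\lambda),\qquad\|m\|\le\|F\|_\infty\|F'\|_\infty.$$
As functions of $s=\sqrt3\delta n$, these integrals are analytic and uniformly bounded on $\{\operatorname{Re}s>-\varepsilon/2\}$. Every subsequential limit vanishes for large real $s$, and therefore at $s=0$. This proves the claim.

Let $K'$ be the union of the two sets in $\{u_2>0\}$, and $K''$ the set in $\{u_2<0,\ u_3>0\}$. Make the following moves, each by a sufficiently large distance:

1. Move $K'$ in direction $e_2$, using the line $u_2=0$. It then lies in $\{u_3<-3\}$.
2. Move $K''$ in direction $e_3$, using $u_3=0$. It then lies in $\{u_2<-3\}$.
3. Move $K''$ in direction $-e_2$, using $u_2=-3$. It then lies in $\{u_1>\frac12,\ u_3>0\}$.
4. Move $K'$ in direction $-e_3$, using $u_3=-3$. It then lies in $\{u_1>\frac12\}$.

The final arrangement is null. Apply the claim four times, backwards. ∎

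To pass to general observables, we need to truncate likelihood ratios. Split a topological annulus $A$ into three concentric annuli. Let $\mathcal E$ be the event that the first and third both contain separating even contours.

**Lemma 17.** *Let $\mathbb P$ be either $\nu$, or $\mu$ conditioned on even cuts along lattice approximations of finitely many fixed disjoint arcs. Let $\overline A$ lie in $B(0,6)$ and avoid the arcs. Let $\mathcal G$ be generated by some spins outside $A$. Then $1/\mathbb P[\mathcal E\mid\mathcal G]$ is tight as $\delta\to0$.*

*Proof.* It suffices to prove this for a larger $\sigma$-field. We first show that, for fixed $r>0$ and large $K$, with high probability no path of diameter at least $r$ with $|h|>K$ meets $A$. For $\nu$ this is Lemma 8(i).

In the second case, by (2), a large fixed disc contains an even contour around $A$ and the arcs, with high probability. Condition on the outermost one. Write $\frac12+4n_0$ for its level and $\frac12+4n_j$ for the levels of the arcs. The joint weight of $(h,n_0,n_1,\dots)$ is log-supermodular and invariant under a common shift. Summing out variables preserves log-supermodularity, so the law of $n_j-n_0$ is log-concave, as in [She05].

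With probability at least $c$, even cuts connect the $j$-th arc to the contour, and then $n_j=n_0$. Log-concave laws on $\mathbb Z$ with mass at least $c$ at zero are tight. Normalize $n_0=0$, condition on the heights along the contour and the arcs, and apply Lemma 8(i).

Now reveal the heights outside a slightly thinner annulus $A'$, and the clusters of $\{|h|>K\}$ attached to the revealed set, together with their neighbours. Take $r$ small. With high probability, both components of $A\setminus A'$ contain separating circuits with $|h|\le K$, and the exploration stays within distance $2r$ of the complement of $A'$.

The unexplored set has boundary values in $[-K,K]$. By Lemma 6(i), with conditional probability bounded below, the first and third annuli also contain separating circuits with $h\ge K+4$. Between a low and a high circuit lies a level line whose level is in $\frac12+4\mathbb Z$. It is an even contour. ∎

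*Proof of Proposition 15.* **Step 1: passage to $\mu$.** Let $Y$ be the spins on the outer vertex boundary of $B(0,3)$. By the Markov property, we may assume that $F=F(Y)$. Put $\rho(y)=\nu[Y=y]/\mu[Y=y]$, so that $\nu[g(X)F]=\mu[g(X)F\rho(Y)]$.

Take $A=A(0,4,5)$ and condition on the outermost even contour in its outer third. Inside it, the conditional law is that of $\mu$ given the same contour. Lemma 7 gives $\nu[Y=y,\mathcal E]\le C\mu[Y=y]$, that is,
$$\rho(Y)\le C/\nu[\mathcal E\mid Y].$$
By Lemma 17, $\rho(Y)$ is tight under $\nu$. After truncating $\rho$, it is enough to prove that $\mu[g(X)F(Y)]\to0$ uniformly in $|F|\le1$.

**Step 2: opening four gaps.** Fix a cycle $\Gamma$ of the hexagonal lattice approximating the unit circle. Let $P$ consist of the four points where the circle meets the lines $u_2=0$ and $u_3=0$. Take $\varepsilon'\ll\varepsilon\ll1$.

Let $\mu_2$ be $\mu$ conditioned on even cuts at the cells of $\Gamma$ within distance $\varepsilon$ of $P$. Define $\mu_1$ in the same way, but omit the cells within distance $\varepsilon'$ of $P$. Let $S$ be the spins on the cells of $\Gamma$ farther than $\varepsilon$ from $P$.

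Under $\mu_2$, the two sides of $\Gamma$ are independent given $S$. Put $J(S)=\mu_2[F\mid S]$. Applying (M) around each point of $P$, first to compare $\mu$ with $\mu_2$ and then $\mu_2$ with $\mu_1$, we get
$$\mu[g(X)F]=\mu_1[g(X)J(S)]+O\big(\varepsilon^\alpha+(\varepsilon'/\varepsilon)^\alpha\big).\tag{7}$$
The annuli used here are clear, since the only conditions are even cuts.

**Step 3: factorization.** Write $S=(S_1,\dots,S_4)$ and $\mu_1=\mu[\,\cdot\mid D_1\cap\dots\cap D_4]$, where $S_i$ and $D_i$ belong to the $i$-th arc of the circle. Choose thin Jordan neighbourhoods $U_i$ of the four shortened arcs, whose closures satisfy the assumptions of Lemma 16. Let $Y_i$ be the spins on the outer vertex boundary of $U_i$. Put
$$E_i(s)=D_i\cap\{S_i=s\},\qquad\rho_i(s,Y_i)=\frac{\mu[E_i(s)\mid Y_i]}{\mu[E_i(s)]}.$$

Apply Lemma 7 in an annulus surrounding the arc inside $U_i$. It gives $\mu[E_i(s),\mathcal E,Y_i=y]\le C\mu[E_i(s)]\mu[Y_i=y]$, so
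$$\rho_i(S_i,Y_i)\le C/\mu_1[\mathcal E\mid S_i,Y_i].$$
By Lemma 17, the variables $\rho_i(S_i,Y_i)$ are tight under $\mu_1$.

Under $\mu$, the configurations in the $U_i$ are independent given the spins outside them. Therefore
$$\mu_1\big[g(X)J(S)\mathbf 1_{\max_i\rho_i\le K}\big]=\sum_sJ(s)\frac{\prod_i\mu[E_i(s_i)]}{\mu[\bigcap_iD_i]}\;\mu\Big[g(X)\prod_i(\rho_i\mathbf 1_{\rho_i\le K})(s_i,Y_i)\Big].$$
The fractions sum to at most $1$, by positive association. For fixed $K$, the last expectation tends to zero uniformly in $s$, by Lemma 16. Let $\delta\to0$, then $K\to\infty$, then $\varepsilon'\to0$, and finally $\varepsilon\to0$ in (7). ∎

*Proof of Theorem 14.* By (1), (3) and Lemma 8(ii), the variables $(h,f)$ have bounded fourth moments. Proposition 15 thus has the following consequence. If $f$ is supported in a sufficiently small disc around a point of $\Omega$, then
$$\mathbb E(h,\Delta f)\to0,\qquad\operatorname{Var}(h,\Delta f)\to\sigma^2\|\nabla f\|_2^2.\tag{8}$$
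If the point lies outside the support of another test function $k$, and the disc is small enough, then also
$$\operatorname{Cov}\big((h,\Delta f),(h,k)\big)\to0.\tag{9}$$

**The mean.** By (1), $m^\delta=\mathbb Eh=\mathbb E\psi$ takes values in $[0,1]$. By (8), every weak limit $m$ is harmonic. Let $\omega^\delta$ be the harmonic measure of $(b^\delta a^\delta)$.

If $\omega^\delta(z)$ is small, then $z$ is separated from that arc by a quadrilateral of extremal length at least $c\log(1/\omega^\delta(z))$, with unmarked sides on $(a^\delta b^\delta)$. The interface must cross it for $z$ to lie on its left. Theorems 9 and 10 give $m\le C\omega^c$, and likewise $1-m\le C(1-\omega)^c$. Hence $m=\omega$.

**The covariance.** By (1),
$$\operatorname{Cov}(h(z),h(z'))=\operatorname{Cov}(\psi(z),\psi(z'))+\mathbb EN(z,z').\tag{10}$$
This is bounded in absolute value by $C\log(2+|z-z'|^{-1})$. Write a subsequential weak limit as $\sigma^2G_\Omega+\mathcal R$.

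By (9), $\Delta_z\mathcal R=0$ off the diagonal. By (8) and polarization, $\Delta_z\Delta_{z'}\mathcal R=0$ near the diagonal, and hence everywhere. For each test function $f$, the distribution $\mathcal R(\Delta f,\cdot)$ is therefore harmonic and vanishes off $\operatorname{supp}f$, so it is zero. Thus $z\mapsto\mathcal R(z,k)$ is a bounded harmonic function. It remains to show that its boundary values vanish away from $a,b$.

By symmetry, let $z$ approach a prime end of $(ab)$, after $\delta\to0$, and let $z'\in\operatorname{supp}k$. The first term of (10) is at most $m^\delta(z)$ in absolute value, which tends to zero.

For the second, choose strip coordinates with $(ba)$ and $z'$ in $\{\operatorname{Re}<-3L\}$ and $z$ in $\{\operatorname{Re}>2L\}$, where $L\to\infty$. By Theorem 9, with probability tending to one, $\gamma$ stays in $\{\operatorname{Re}<-2L\}$. The sites of $V^\circ$ on its right then include all sites of $S_L$, and they have zero boundary values.

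If $N(z,z')\ge1$, then with probability $\frac12$ the outermost of these loops is lined with positive sites, which cross $S_L$. Lemma 4(i) and Proposition 11 give $\mathbb P[N(z,z')\ge1]\to0$. By Lemma 8(ii) and the Cauchy–Schwarz inequality, $\mathbb EN(z,z')\to0$. Hence $\mathcal R=0$. ∎

*Proof of Theorem 1.* Choose conformal maps $w^\delta:(\Omega^\delta;a^\delta,b^\delta)\to(\mathbb H;0,\infty)$ converging to the corresponding map $w$ for $\Omega$. By Radó's theorem, the associated maps from the closed unit disc converge uniformly. So it is enough to identify the subsequential limits given by Theorems 9 and 10.

Fix one such limit, with driving function $W$ and Loewner maps $\partial_tg_t=2/(g_t-W_t)$. Couple the curves and driving functions so that they converge almost surely. Put $Z_t(z)=g_t(w(z))-W_t$ and $\omega_t=\frac1\pi\arg Z_t$.

Take $f$ supported in a small disc on which $\operatorname{Im}w>3\sqrt{t_1}$. Hulls up to time $t_1$ have height at most $2\sqrt{t_1}$, so they stay away from this disc. For $t\le t_1$, let $\mathcal F^\delta_t$ be generated by the interface up to the first step at which its Loewner time reaches $t$.

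The remaining Dobrushin domains converge almost surely, in the Carathéodory sense, to the slit domain $\Omega_t$ with its marked points. Here Beurling's estimate shows that deleting the visited triangles, rather than the curve alone, is immaterial. By Theorem 14,
$$\mathbb E[(h,f)\mid\mathcal F_t^\delta]\to(\omega_t,f).$$
The left sides are uniformly bounded martingales. Hence $(\omega_t,f)$ is a martingale in the filtration of $W$. Concentrating $f$ at a point, we see that $\arg Z_t(z)$ is a martingale for $t<\frac19(\operatorname{Im}w(z))^2$. This is the observable of [SS05].

Stop when $t+|W_t|$ reaches a fixed number $K$. Up to that time, as $w=w(z)\to\infty$,
$$\arg Z_t=\arg w-W_t\operatorname{Im}\frac1w-\frac{W_t^2-4t}2\operatorname{Im}\frac1{w^2}+O_K(|w|^{-3}).$$
Letting $w\to\infty$ along the imaginary axis shows that the stopped process $W_t$ is a martingale. The ray $\arg w=\pi/4$ then gives the same for $W_t^2-4t$. By Lévy's characterization, $W=2B$ for a standard Brownian motion $B$. So every subsequential limit is $\mathrm{SLE}(4)$. ∎

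*Proof of Theorem 3.* Keep this notation, with $f\ge0$ and $f\not\equiv0$. Decompose the variance of $(h,f)$ with respect to $\mathcal F_t^\delta$. The conditional variances are uniformly bounded by (10), so Theorem 14 gives
$$\sigma^2\,\mathbb E\big[G_\Omega(f,f)-G_{\Omega_t}(f,f)\big]=\operatorname{Var}(\omega_t,f).\tag{11}$$
Put $I_t=\int f\operatorname{Im}(1/Z_t)$, which is strictly negative. Since $W=2B$, Itô's formula and the Loewner equation give
$$d(\omega_t,f)=-\frac2\pi I_t\,dB_t,\qquad dG_{\Omega_t}(f,f)=-\frac2\pi I_t^2\,dt.$$
Thus (11) reads $\frac2\pi\sigma^2\,\mathbb E\int_0^tI_s^2\,ds=\frac4{\pi^2}\,\mathbb E\int_0^tI_s^2\,ds$, and $\sigma^2=2/\pi$. ∎

## References

[ADHLM26] E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu, *Conformal invariance of the six-vertex model's height function*, arXiv:2610.07454.

[CDHKS14] D. Chelkak, H. Duminil-Copin, C. Hongler, A. Kemppainen, S. Smirnov, *Convergence of Ising interfaces to Schramm's SLE curves*, C. R. Math. 352 (2014).

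[DGPS21] H. Duminil-Copin, A. Glazman, R. Peled, Y. Spinka, *Macroscopic loops in the loop O(n) model at Nienhuis' critical point*, J. Eur. Math. Soc. 23 (2021).

[DKLM26] H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, *Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$*, arXiv:2603.06268.

[GL25] A. Glazman, P. Lammers, *Delocalisation and continuity in 2D: loop O(2), six-vertex, and random-cluster models*, Comm. Math. Phys. 406 (2025); arXiv:2306.01527v3.

[GM21] A. Glazman, I. Manolescu, *Uniform Lipschitz functions on the triangular lattice have logarithmic variations*, Comm. Math. Phys. 381 (2021).

[KN04] W. Kager, B. Nienhuis, *A guide to stochastic Löwner evolution and its applications*, J. Stat. Phys. 115 (2004).

[KS17] A. Kemppainen, S. Smirnov, *Random curves, scaling limits and Loewner evolutions*, Ann. Probab. 45 (2017).

[LO24] P. Lammers, S. Ott, *Delocalisation and absolute-value-FKG in the solid-on-solid model*, Probab. Theory Related Fields 188 (2024).

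[Nie82] B. Nienhuis, *Exact critical point and critical exponents of O(n) models in two dimensions*, Phys. Rev. Lett. 49 (1982).

[OA26a] OpenAI, *Gaussian free-field limits of weighted integer Lipschitz heights*, preprint, github.com/openai/math (September 2026, revised October 2026).

[OA26b] OpenAI, *The Gaussian free field limit of integer Lipschitz heights with two-arc boundary data*, preprint, github.com/openai/math (2026).

[OA26c] OpenAI, *Uniform real Lipschitz surfaces on the triangular lattice*, preprint, github.com/openai/math (2026).

[Sch07] O. Schramm, *Conformally invariant scaling limits: an overview and a collection of problems*, Proc. ICM Madrid 2006, Vol. I (2007).

[She05] S. Sheffield, *Random surfaces*, Astérisque 304 (2005).

[SS05] O. Schramm, S. Sheffield, *Harmonic explorer and its convergence to SLE₄*, Ann. Probab. 33 (2005).

[SS09] O. Schramm, S. Sheffield, *Contour lines of the two-dimensional discrete Gaussian free field*, Acta Math. 202 (2009).
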